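# The Optimal Hilbert–Schmidt Estimate for Fermionic $k$-Body Operators, Uniformly in $k$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that there is an absolute constant $N_0$ such that, for $N\ge N_0$, the $k$-body operators of a fermionic $N$-particle state satisfy $\|\gamma_k^\Psi\|_{\rm HS}\le k!\binom Nk^{1/2}$ for all $1\le k\le N-1$, with equality only for Slater states. The threshold depends neither on the one-particle space nor on $k$, which may be proportional to $N$. This proves the Hilbert–Schmidt conjecture of Carlen–Lieb–Reuvers and Reuvers for all but finitely many pairs $(N,k)$.

We also give an asymptotic formula for $\|\gamma_k^\Psi\|_{\rm HS}$ as $k\to\infty$, valid uniformly over all states.

## 1 Introduction

Let $\mathfrak h$ be a separable Hilbert space and let $\Psi\in\bigwedge^N\mathfrak h$ be normalized. Its $k$-body operator $\gamma_k^\Psi$ acts on $\mathfrak h^{\otimes k}$ and is given by
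$$\langle\varphi_1\otimes\cdots\otimes\varphi_k,\gamma_k^\Psi\,\psi_1\otimes\cdots\otimes\psi_k\rangle=\langle\Psi,c^*(\psi_1)\cdots c^*(\psi_k)c(\varphi_k)\cdots c(\varphi_1)\Psi\rangle,$$
where $c^*,c$ are the fermionic creation and annihilation operators. It is non-negative, with trace $k!\binom Nk$. For a Slater state, $\gamma_k^\Psi/k!$ is a projection of rank $\binom Nk$. The ratio
$$r_k(\Psi)=\frac{\|\gamma_k^\Psi\|_{\rm HS}^2}{k!^2\binom Nk}$$
therefore equals $1$ on Slater states. For every state, $r_0=r_N=1$, the Schmidt decomposition gives $r_k=r_{N-k}$, and the Pauli bound $\gamma_1^\Psi\le1$ gives $r_1\le1$.

For $k\ge2$ the eigenvalues of $\gamma_k^\Psi/k!$ can be far larger than $1$. If $N$ and $k$ are even, Yang's pairing states have an eigenvalue which tends to $\binom{N/2}{k/2}$ as $\dim\mathfrak h\to\infty$ [13]. Carlen, Lieb and Reuvers [4, Conjecture 2.5] nevertheless conjectured that $r_2\le1$, and Reuvers [10, Conjecture 5.10] conjectured that $r_k\le1$ for every $k$.

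Christiansen [5] proved that $\|\gamma_2^\Psi\|_{\rm HS}\le\sqrt5N$, which has the conjectured order. Visconti [12] extended this to $r_k\le C_k$, with a constant depending on $k$. Recently Reuvers [11], building on work of Parekh [9], showed that correlations of a fixed order are asymptotically those of a mixture of quasi-free states. These results treat $k$ as fixed, and they do not give the conjectured inequality.

### 1.1 Main Results

Our main result is the following.

**Theorem 1.** *There is an absolute constant $N_0$ with the following property. For every $N\ge N_0$, every $1\le k\le N-1$, every $\mathfrak h$ and every normalized $\Psi\in\bigwedge^N\mathfrak h$,*
$$\|\gamma_k^\Psi\|_{\rm HS}\le k!\binom Nk^{1/2}.$$
*Equality holds if and only if $\Psi$ is a Slater state.*

We do not compute $N_0$, and the finitely many pairs $(N,k)$ with $N<N_0$ are not settled here.

Let $\overline\gamma_k$ be the trace-normalized $k$-body operator. Rényi entropies decrease with their order, so Theorem 1 gives, for $N\ge N_0$ and all $k$,
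$$\frac1{1-p}\log\operatorname{tr}\big(\overline\gamma_k^{\,p}\big)\ge\log\binom Nk,\qquad 0<p\le2,$$
where $p=1$ means the von Neumann entropy. In this sense Slater states are the least entangled across every division of the particles, including the division into two halves. The range of $p$ cannot be enlarged: for $p>2$ and large $N$, pairing states violate the inequality.

The theorem also gives $\|\gamma_k^\Psi\|_{\rm op}\le k!\binom Nk^{1/2}$. For even $N$ and $k$, this is within a factor $O(k^{1/4})$ of the pairing value.

#### Operators of High Order

The second result is the main step towards the first. It says that at high order, $r_k$ agrees with a binomial average of its neighbours.

**Theorem 2.** *There are absolute constants $\varepsilon_k\to0$ such that for every $1\le k\le N/2$ and every normalized $\Psi\in\bigwedge^N\mathfrak h$, with $\lambda=k/N$,*
$$\Big|r_k(\Psi)-\sum_{j=0}^N\binom Nj\lambda^j(1-\lambda)^{N-j}r_j(\Psi)\Big|\le\varepsilon_k .$$

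We will see that the average is the expectation of a unitary operator in $\Psi\otimes\Psi$, so it is at most $1$. By itself this only gives $r_k=O(\sqrt k)$. To exclude a narrow peak of $j\mapsto r_j$, we prove that the Fourier transform of the weighted sequence decays. There are three steps:

1. A state which maximizes a high Fourier mode has neither one-body nor pairing order (Proposition 5).
2. Such a state has small $r_j$ for all small $j\ge1$ (Proposition 7).
3. A three-copy inequality transfers this smallness to the average at any order (Proposition 4).

Theorem 1 then follows from the variational equation of a maximizer.

## 2 Proof of the Theorems

Until Section 2.7 we take $d=\dim\mathfrak h<\infty$. No estimate depends on $d$, so the bounds extend to infinite dimension by density. The letter $C$ denotes an absolute constant unless stated otherwise.

Fix an orthonormal basis $(e_p)$ and put $c_p=c(e_p)$, $n_p=c_p^*c_p$ and $\mathcal N=\sum_pn_p$. Let $(e_I)$ be the Slater basis of the Fock space $\mathcal F$, and let $c_I^*=e_I\wedge\cdot\,$. The Majorana operators $\chi_1,\dots,\chi_{2d}$ are defined by $c_p=(\chi_{2p-1}+i\chi_{2p})/2$, and $\chi_S$ denotes their ordered product over a set $S$.

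A *form* is a map $E(\psi_1,\psi_2;\psi_3,\psi_4)$ which is linear in the first two entries and antilinear in the last two. We write $E(\Psi)$ when all entries equal $\Psi$, and $\|E\|$ for the supremum of $|E|$ over unit vectors of $\bigwedge^N\mathfrak h$. With $\Gamma_k(\psi,\psi')=(\langle c_{I'}\psi',c_I\psi\rangle)_{|I|=|I'|=k}$, we extend $r_k$ to the form
$$r_k=\binom Nk^{-1}\operatorname{tr}\big(\Gamma_k(\psi_1,\psi_3)\Gamma_k(\psi_2,\psi_4)\big).$$

### 2.1 A Generating Function

For $u,v\ge0$ and $\psi\in\mathcal F$, let $X(\psi)=X_{u,v}(\psi)$ be the operator on $\mathcal F$ with entries
$$X(\psi)_{I,J}=v^{|I|/4}u^{|J|/4}\langle e_I\wedge e_J,\psi\rangle.$$
Unless stated otherwise, $u=1-v$. For vectors of the same parity define
$$G_{v,\phi}=\operatorname{tr}\big(e^{i\phi\mathcal N}X(\psi_1)X(\psi_3)^*X(\psi_2)X(\psi_4)^*\big),\qquad F_v=G_{v,0}.\tag{2.1}$$
These forms do not depend on the basis, and on $\bigwedge^N\mathfrak h$,
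$$G_{v,\phi}=\sum_{j=0}^N\binom Nju^{N-j}v^je^{ij\phi}\,r_j.\tag{2.2}$$

On $\mathcal F\otimes\mathcal F$ we write $c_p$ for $c_p\otimes1$ and put $c_p'=(-1)^{\mathcal N}\otimes c_p$. If $O$ is a polynomial in the $c_p,c_p^*$, then $O'$ is the same polynomial in the primed operators.

**Proposition 3.** *For each $p$ in a finite ordered set, let $(O_{p,s})_s$ be a finite family of even or odd polynomials in Majorana operators, where different $p$ involve disjoint sets of them. Put $O_{\mathbf s}=\prod_pO_{p,s_p}$ and $U_p=\sum_sO_{p,s}O_{p,s}'^*$. For vectors of the same parity,*
$$\sum_{\mathbf s}\langle\psi_3,O_{\mathbf s}\psi_1\rangle\langle\psi_4,O_{\mathbf s}^*\psi_2\rangle=\Big\langle\psi_3\otimes\psi_4,\prod_pU_p\,\psi_1\otimes\psi_2\Big\rangle.$$
*In particular, $\sum_{\mathbf s}|\langle\psi_3,O_{\mathbf s}\psi_1\rangle|^2\le\prod_p\|U_p\|$ for unit vectors.*

**Proof:** Each $O_{p,s}O_{p,s}'^*$ is even, so it commutes with all operators belonging to other indices. Hence $\prod_pU_p=\sum_{\mathbf s}O_{\mathbf s}O_{\mathbf s}'^*$. Odd $O_{\mathbf s}$ contribute to neither side, and $O_{\mathbf s}'=1\otimes O_{\mathbf s}$ for even $O_{\mathbf s}$. For the last claim take $\psi_2=\psi_3$ and $\psi_4=\psi_1$. $\square$

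For $x,y\in\mathbb C^2$, let $\mathcal O_p(x,y)$ be the family
$$x_1(1-n_p)+y_1n_p,\quad x_2(1-n_p)+y_2n_p,\quad\beta c_p,\quad\beta c_p^*,\qquad\beta^2=|\det(x,y)|.$$
Its operator $U_p$ equals $|x|^2$ where $n_p+n_p'=0$ and $|y|^2$ where $n_p+n_p'=2$. Where $n_p+n_p'=1$, it is the matrix with rows $(\langle x,y\rangle,\beta^2)$ and $(-\beta^2,\langle y,x\rangle)$, which is $|x||y|$ times a unitary. Thus
$$\|U_p\|=\max(|x|^2,|y|^2).\tag{2.3}$$

The $(I,I')$ entry of $X(\psi_1)X(\psi_3)^*$ is $v^{(|I|+|I'|)/4}\langle\psi_3,c_{I'}^*u^{\mathcal N/2}c_I\psi_1\rangle$. Up to sign, these entries are the numbers $\langle\psi_3,O_{\mathbf s}\psi_1\rangle$ for $x=(1,0)$ and $y=(\sqrt u,\sqrt v)$. Therefore
$$G_{v,\phi}=\sum_{\mathbf s}e^{i\phi|I|}\langle\psi_3,O_{\mathbf s}\psi_1\rangle\overline{\langle\psi_2,O_{\mathbf s}\psi_4\rangle}.\tag{2.4}$$
With $v=\sin^2\vartheta$, Proposition 3 gives $F_v=\langle\psi_3\otimes\psi_4,R_v\,\psi_1\otimes\psi_2\rangle$, where
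$$R_v=e^{\vartheta\sum_p(c_p^*c_p'-c_p'^*c_p)}=\prod_{a=1}^{2d}(\mathsf c+\mathsf s\,\chi_a\chi_a'),\qquad\mathsf c=\cos\tfrac\vartheta2,\quad\mathsf s=\sin\tfrac\vartheta2.$$
The generator is the two-copy operator used by Bravyi [3]; see [7] for a related bosonic identity. We record three consequences.

First, $R_v$ is unitary. By scaling, the Schatten $4$-norm of $X$ therefore obeys
$$\|X_{u,v}(\psi)\|_4\le\|(u+v)^{\mathcal N/4}\psi\|\tag{2.5}$$
for all $u,v\ge0$ and all $\psi$ of definite parity. Hölder's inequality gives $\|G_{v,\phi}\|\le1$.

Second, Proposition 3 for the families $\{\sqrt{\mathsf c},\sqrt{\mathsf s}\chi_a\}$ gives
$$F_v=\sum_S\mathsf c^{2d-|S|}\mathsf s^{|S|}\langle\psi_3,\chi_S\psi_1\rangle\langle\psi_4,\chi_S^*\psi_2\rangle.\tag{2.6}$$

Third, $\sum_pc_p^*c_p'$ and its adjoint generate a representation of $\mathfrak{su}(2)$, in which $\bigwedge^N\mathfrak h\otimes\bigwedge^N\mathfrak h$ has weight zero and $R_v$ is a rotation by $2\vartheta$. If $\mathsf S$ is the total spin and $P_n$ is the Legendre polynomial, then on $\bigwedge^N\mathfrak h$,
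$$F_v=\langle\psi_3\otimes\psi_4,P_{\mathsf S}(1-2v)\,\psi_1\otimes\psi_2\rangle.\tag{2.7}$$
We will combine this with Martin's inequality [8],
$$|P_n(\cos\omega)|\le\big(1+n(n+1)\sin^2\omega\big)^{-1/4}.\tag{2.8}$$

### 2.2 Passing from High to Low Orders

By (2.2), $F_v$ mainly involves orders near $Nv$. The next inequality lets us make $v$ as small as we like, at the cost of one fixed power. The cancellation of anticommuting terms in its proof also underlies the Lovász theta bound of Hastings and O'Donnell [6].

**Proposition 4.** *Let $0<\tilde v\le v\le\frac12$. There is $v'\in[\tilde v/8,\tilde v]$ such that $F_v(\psi)^4\le F_{v'}(\psi)$ for every unit vector $\psi$ of definite parity.*

**Proof:** The operators $h_S=\overline{\langle\psi,\chi_S\psi\rangle}\chi_S$ are self-adjoint, and they vanish for odd $|S|$. Identify sets with elements of $\{0,1\}^{2d}$. For a real symmetric matrix $g$ put
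$$w(g)=\sum_{S,S'}(g^{\otimes2d})_{S,S'}\langle h_S\psi,h_{S'}\psi\rangle,\qquad g=\begin{pmatrix}x&b\\b&y\end{pmatrix}.$$
This function has two properties.

* We have $w(g)\le w(|g|)$, since $g^{\otimes2d}\le|g|^{\otimes2d}$. Here $|g|=\sqrt{g^2}$.
* It is even in $y$. Indeed, $h_S$ and $h_{S'}$ anticommute when $|S\cap S'|$ is odd, so these terms cancel in pairs.

Let $g_0$ have $(x,b,y)=(\mathsf c^2,\mathsf{cs},\mathsf s^2)$. By (2.6) and Cauchy–Schwarz, $F_v(\psi)^2\le w(g_0)$. Obtain $g_{j+1}$ from $g_j$ by changing the sign of $y_j$ and then taking the absolute value of the matrix. Then $F_v(\psi)^2\le w(g_j)$ for all $j$.

Neither operation changes the diagonal of $g^2$. Hence $x_j^2+b_j^2=\mathsf c^2$ and $y_j^2+b_j^2=\mathsf s^2$, which gives $x_j^2-y_j^2=\sqrt u$ and $1\le\operatorname{tr}g_j\le\sqrt2$. The off-diagonal entry of $g_{j+1}^2$ is $b_{j+1}\operatorname{tr}g_{j+1}=b_j(x_j-y_j)$, so
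$$\frac{b_{j+1}}{b_j}=\frac{\sqrt u}{\operatorname{tr}g_j\operatorname{tr}g_{j+1}}\in\Big[\frac{\sqrt u}2,\sqrt u\Big].$$
The numbers $v_j=8b_j^2(1-2b_j^2)$ thus tend to zero, with $v_0\ge v$ and $v_{j+1}\ge v_j/8$. One of them lies in $[\tilde v/8,\tilde v]$. It remains to prove that $w(g_j)^2\le F_{v_j}(\psi)$.

Drop the index $j$, and add a third copy of $\mathcal F$ with Majorana operators $\chi_a''$. Expanding as in Proposition 3 gives
$$w(g)=\Big\langle\psi^{\otimes3},\prod_a\big(x+b\chi_a\chi_a'+b\chi_a\chi_a''+y\chi_a\chi_a'\chi_a\chi_a''\big)\psi^{\otimes3}\Big\rangle.$$
Put $\tilde{\mathsf c}=\sqrt{x^2+y^2}$, $\tilde{\mathsf s}=\sqrt2b$ and $\tilde\chi_a=(\chi_a'+\chi_a'')/\sqrt2$. Choose a unitary $V_a=e^{t\chi_a'\chi_a''}$ with $\tilde{\mathsf c}V_a^2=x-y\chi_a'\chi_a''$. Since $V_a\tilde\chi_aV_a=\tilde\chi_a$, the $a$-th factor equals $V_a(\tilde{\mathsf c}+\tilde{\mathsf s}\chi_a\tilde\chi_a)V_a$. Therefore
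$$w(g)=\sum_S\tilde{\mathsf c}^{2d-|S|}\tilde{\mathsf s}^{|S|}\langle\psi,\chi_S\psi\rangle\langle\xi_1,\tilde\chi_S^*\xi_2\rangle$$
for two even unit vectors $\xi_1,\xi_2$ of the last two copies.

Now apply Cauchy–Schwarz. We have $\tilde{\mathsf c}^2+\tilde{\mathsf s}^2=1$ and $(2\tilde{\mathsf c}\tilde{\mathsf s})^2=v_j$. The sum involving $\psi$ is $F_{v_j}(\psi)$ by (2.6), and the other sum is at most $1$ by Proposition 3. $\square$

### 2.3 Oscillation Excludes Order

Let $\mathcal K$ consist of the following self-adjoint operators:

* $d\Gamma(A)=\sum_{p,q}A_{pq}c_p^*c_q$, with $A=A^*$ and $\|A\|_{\rm HS}\le1$;
* $B+B^*$, with $B=\sum_{p<q}B_{pq}c_qc_p$ and $\sum|B_{pq}|^2\le1$.

On an $N$-particle state these can have size $\sqrt N$, as they do on Slater states and pairing states.

**Proposition 5.** *Let $0<v\le\frac12$, let $\psi_2,\psi_3,\psi_4\in\bigwedge^N\mathfrak h$ be unit vectors, and define $\xi\in\bigwedge^N\mathfrak h$ by $\langle\xi,\psi\rangle=G_{v,\phi}(\psi,\psi_2;\psi_3,\psi_4)$. For $K\in\mathcal K$ and $m\ge1$,*
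$$\|K^m\xi\|\le\Big(\frac{Cm}{v\sigma}\Big)^{m/2},$$
*where $\sigma=1-\cos\phi$ if $K=d\Gamma(A)$, and $\sigma=\sin^2\phi$ if $K=B+B^*$.*

**Proof:** The identity defining $\xi$ holds for all $\psi$ of parity $(-1)^N$, since both sides vanish on the other particle numbers. It suffices to show that $\|e^{tK}\xi\|\le\exp(Ct^2/(v\sigma))$ for real $t$, and then to optimize over $t$.

*Pair operators.* In a suitable basis, $B=\sum_j\mu_jb_j$ with $b_j=c_{2j}c_{2j-1}$, $\mu_j\ge0$ and $\sum\mu_j^2\le1$. The definition of $X$ gives
$$BX(\psi)=\sqrt v\,X(B\psi),\qquad X(\psi)B^*=\sqrt u\,X(B\psi).$$
The operators $V(z)=e^{zB^*}e^{-\bar zB}$ and $e^{t(B+B^*)}e^{-2tB^*}$ factor over $j$, and in each factor the first-order term is skew-adjoint. Their norms are thus at most $e^{C|z|^2}$ and $e^{Ct^2}$. Moreover,
$$X(\psi)V(z/\sqrt u)X(\psi')^*=X(e^{zB}\psi)X(e^{-zB}\psi')^*,$$
$$X(\psi')^*V(\bar z/\sqrt v)X(\psi)=X(e^{zB}\psi')^*X(e^{-zB}\psi).$$
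Insert these operators at the four junctions of the trace (2.1). The exponentials cancel on $\psi_2,\psi_3,\psi_4$. Since $Be^{i\phi\mathcal N}=e^{2i\phi}e^{i\phi\mathcal N}B$, the vector $\psi_1$ is replaced by $e^{z(1-e^{2i\phi})B}\psi_1$. Hölder's inequality and (2.5) give
$$|\langle\xi,e^{z(1-e^{2i\phi})B}\psi_1\rangle|\le e^{C|z|^2/v}\|\psi_1\|.$$
Taking $z(1-e^{2i\phi})=2t$ bounds $\|e^{2tB^*}\xi\|$, and hence $\|e^{tK}\xi\|$.

*One-body operators.* Diagonalize $A$, with eigenvalues $a_p$, and put $\rho_p=e^{|ta_p|}$ and $V=\prod_p\rho_p^{n_p}$. For a unit vector $\psi$, both $e^{tK}\psi$ and $\psi_3$ are images under $V$ of vectors of norm at most $1$. So it suffices to bound $G_{v,\phi}(V\psi_1,\psi_2;V\psi_3,\psi_4)$ for arbitrary unit vectors.

In (2.4), the first matrix element now belongs to the families $\mathcal O_p(x,\rho_p^2y_\phi)$ with $y_\phi=(\sqrt u,e^{i\phi}\sqrt v)$, up to a phase on the odd members. The second belongs to $\mathcal O_p(x,y_0)$. The sum is unchanged if we apply
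$$\tau_p=\begin{pmatrix}1&h_p\\0&1\end{pmatrix},\qquad h_p=\frac{2|ta_p|(1-e^{-i\phi})}{\sqrt{uv}\,(1-\cos\phi)},$$
to the two even members of the first family, and $(\tau_p^*)^{-1}$ to those of the second. This preserves the determinants. Direct calculation gives $|\tau_px|=1$ and
$$|\tau_py_\phi|^2=1-4|ta_p|+v|h_p|^2,\qquad|(\tau_p^*)^{-1}x|^2,\ |(\tau_p^*)^{-1}y_0|^2\le1+|h_p|^2.$$
By Cauchy–Schwarz, Proposition 3 and (2.3), the form is at most $\exp(\sum_p|h_p|^2)\le\exp(16t^2/(v\sigma))$ in modulus. $\square$

### 2.4 Correlations of Low Order

Put $(a_1,\dots,a_{2d})=(c_1^*,\dots,c_d^*,c_1,\dots,c_d)$. To $Z\in\bigwedge^q\mathbb C^{2d}$ we associate the normal-ordered polynomial $\widehat Z=\sum_SZ_Sa_S$, and we define $Z^*$ by $\widehat{Z^*}=\widehat Z^*$. Let $\partial_S$ be contraction with the basis vector indexed by $S$, so that
$$\sum_{|S|=s}\|\partial_SZ\|^2=\binom qs\|Z\|^2.$$
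A *component* of $Z$ is its part with a given number of creation operators. The moment tensor $T_q(\psi)=T_q(\psi)^*$ is defined by $\langle T_q(\psi),Z\rangle=\langle\psi,\widehat Z\psi\rangle$. The component of $T_{2k}(\Psi)$ with $k$ creation operators has squared norm $\binom Nkr_k(\Psi)$.

Let $Z,W$ have degrees $q,q'$. By Wick's theorem, $\widehat Z\widehat W-\widehat{Z\wedge W}$ is a sum of normal-ordered polynomials of degrees $q+q'-2,\ q+q'-4,\dots$. Their coefficient norms are at most $C_{q,q'}\|Z\|\|W\|$, where $C_{q,2},C_{2,q}\le Cq^2$. Moving the factors of $\widehat Z$ through $\widehat W^*$ one at a time also gives
$$\widehat Z\,\widehat W^*-(-1)^{qq'}\widehat W^*\widehat Z=\sum_{S\ne\emptyset}\pm\,\widehat{\partial_SW}^{\,*}\,\widehat{\partial_SZ}.\tag{2.9}$$

We now use Bell's anticommutator argument [1], as in [5]. For odd $q$, (2.9) with $W=Z$ yields
$$\|\widehat Z\psi\|^2\le\sum_{|S|\ge1}\|\widehat{\partial_SZ}\psi\|^2.\tag{2.10}$$
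If $q$ is even and $Z$ is a component with $i\ge1$ creation operators, then $\widehat Z=i^{-1}\sum_{p\le d}c_p^*\widehat{\partial_pZ}$. Cauchy–Schwarz and (2.10) give
$$|\langle\psi',\widehat Z\psi\rangle|^2\le q\,\langle\psi',\mathcal N\psi'\rangle\sum_{|S|\ge2}\|\widehat{\partial_SZ}\psi\|^2.\tag{2.11}$$
The component with $i=0$ is treated by taking adjoints. By induction on $q$, for $1\le q\le N$ and $\psi$ with at most $2N$ particles,
$$\|\widehat Z\psi\|\le(2q)^{Cq}N^{\lfloor q/2\rfloor/2}\|Z\|\|\psi\|.\tag{2.12}$$

To improve on (2.12), we split a state into states with small fluctuations. This is a weak-measurement version of the conditioning argument familiar from de Finetti theorems; compare [2].

Given a seminorm $|\cdot|$ on $\mathcal F$, an integer $Q\ge2$ and a number $L\ge2$, let $\mathcal B_j$ be the set of vectors $\psi$ with at most $N+jQ$ particles, $\|\psi\|\le1$ and $|\psi|\le L^j$. These sets are absolutely convex and increase with $j$.

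**Proposition 6.** *Let $x\mapsto O(x)$ be a linear map from a Euclidean space $\mathcal X$ to self-adjoint operators, and let $\mathcal X_0\subset\mathcal X$ be a subspace. Define $\mathbf T(\psi)\in\mathcal X$ by $\langle\mathbf T(\psi),x\rangle=\langle\psi,O(x)\psi\rangle$. Let $\eta>0$ be smaller than an absolute constant, and let $j_1=j_0+\lceil\eta^{-14}\rceil$. Suppose that*
$$O(y)\psi\in\mathcal B_{j+1},\qquad|\langle\psi',O(x)\psi\rangle|\le1,\qquad|\langle\psi',[O(x),O(y)]\psi\rangle|\le\eta^5$$
*for all $j\le j_1$, all $\psi,\psi'\in\mathcal B_j$, and all unit vectors $x\in\mathcal X$, $y\in\mathcal X_0$.*

*Then for each unit vector $\psi\in\mathcal B_{j_0}$ there is a random unit vector $\tilde\psi\in\mathcal B_{j_1}$ with $\|\mathbb E\mathbf T(\tilde\psi)-\mathbf T(\psi)\|\le C\eta$, such that in every outcome all these $O(y)$ have variance at most $\eta$.*

**Proof:** Suppose some $O(y)$ has variance larger than $\eta$ in a unit vector $\psi\in\mathcal B_j$. Put $A=O(y)-\langle\psi,O(y)\psi\rangle$, $t=\eta^5$ and
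$$\psi_\pm=(1\pm tA-\tfrac12t^2A^2)\psi.$$
Then $\|\psi_\pm\|^2=1+O(t^3)$, and the normalized vectors lie in $\mathcal B_{j+3}$. With expectations taken in $\psi$,
$$\frac12\sum_\pm\langle\psi_\pm,O(x)\psi_\pm\rangle=\langle O(x)\rangle-\frac{t^2}2\langle[A,[A,O(x)]]\rangle+\frac{t^4}4\langle A^2O(x)A^2\rangle.$$
Replace $\psi$ by $\psi_\pm/\|\psi_\pm\|$, with a uniformly random sign. By the hypotheses, the mean of $\mathbf T$ changes by $O(t^3)$. The two possible values of $\langle\mathbf T,y\rangle$ differ by $4t\langle A^2\rangle+O(t^3)$. Hence the mean of $\|\mathbf T\|^2$ increases by at least $t^2\eta^2=\eta^{12}$.

Repeat this step until all variances are at most $\eta$, but at most $\lceil\eta^{-13}\rceil$ times. Since $\|\mathbf T\|\le1$, the expected number of steps is at most $\eta^{-12}$. So the limit is reached with probability at most $\eta$. The total change in the mean of $\mathbf T$ is $O(\eta^2)$. Conditioning on stopping before the limit proves the claim. $\square$

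We can now show that the absence of order in the sense of Proposition 5 makes all correlations of low order small. For $\kappa\le N$ put
$$Q=2\lceil\log^2\kappa\rceil,\qquad\theta=\kappa^{-1/300},\qquad m_0=\lfloor\kappa^{1/5}\rfloor,\qquad\varrho=\sqrt N\kappa^{-1/4},$$
$$|\psi|=\sup\{\varrho^{-m}\|K^m\psi\|:K\in\mathcal K,\ 0\le m\le m_0\}.$$

**Proposition 7.** *Let $\kappa\le N$ exceed an absolute constant. If $\psi\in\bigwedge^N\mathfrak h$ is a unit vector with $|\psi|\le\kappa$, then*
$$\binom Njr_j(\psi)\le(\theta^2N)^j\qquad\text{for }j\le Q/2.$$

**Proof:** We write $\lesssim$ for inequality up to a factor $Q^C$, which is smaller than any fixed positive power of $\kappa$. We use the sets $\mathcal B_j$ with $L=\kappa^Q$. Put
$$\Lambda_{2i}=(\theta\sqrt N)^i,\qquad\Lambda_{2i+1}=Q\Lambda_{2i},\qquad J_q=(Q-q+1)(\lceil\theta^{-42}\rceil+2),$$
and $\Lambda_q=0$ for $q<0$. For large $\kappa$ we have $L^{J_0+1}\le e^{m_0}$, and all vectors below have at most $2N$ particles.

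We first note two facts about $\psi\in\mathcal B_{J_0+1}$. The spectral theorem gives $\|K\psi\|\le\|K^{m_0}\psi\|^{1/m_0}\le e\varrho$. Every quadratic $\widehat B$ is a combination of four elements of $\mathcal K$, so
$$\|\widehat B\psi\|\le C\varrho\|B\|,\qquad B\in\textstyle\bigwedge^2\mathbb C^{2d}.\tag{2.13}$$
Next, $\operatorname{ad}_K$ does not raise the degree of a polynomial, and it multiplies the coefficient norm by at most $Q^C$. We expand $K^m\widehat Z=\sum_l\binom ml\operatorname{ad}_K^l(\widehat Z)K^{m-l}$ and use (2.12). For unit $Z$ of degree $q\le Q$, this gives
$$|\widehat Z\psi|\le Q^{CQ}N^{\lfloor q/2\rfloor/2}(1+Q^C/\varrho)^{m_0}|\psi|\le L\Lambda_q|\psi|.\tag{2.14}$$

We prove by induction on $q\le Q$ that
$$\widehat Z\,\mathcal B_j\subset\Lambda_q\mathcal B_{j+1}\quad\text{for unit }Z\text{ of degree }q\text{ and }j\le J_q.\tag{2.15}$$
The vector in the proposition lies in $\mathcal B_1$, so this gives $\|T_{2j}(\psi)\|\le\Lambda_{2j}$, which implies the claim. By (2.14), only the bound $\|\widehat Z\psi\|\le\Lambda_q$ needs proof.

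The case $q=0$ is trivial. For odd $q$, (2.10) gives $\|\widehat Z\psi\|^2\le\sum_{s\ge1}Q^s\Lambda_{q-s}^2\le\Lambda_q^2$.

Let $q\ge2$ be even, and put $\Lambda=\Lambda_{q-2}$. For $\psi\in\mathcal B_{J_{q-1}}$ and $Z$ of degree $q'\le q$, the induction hypothesis gives
$$\sum_{|S|\ge s}\|\widehat{\partial_SZ}\psi\|^2\lesssim\Lambda_{q'-s}^2\|Z\|^2,\qquad s=1,2,3.\tag{2.16}$$

*Step 1: Reduction to small variances.* Let $\mathcal X$ consist of the pairs $(Z,W)$ of degrees $q$ and $q-2$ with $Z^*=Z$ and $W^*=W$. Let $\mathcal X_0=\{Z=0\}$ and
$$O(Z,W)=\frac{\widehat Z}{Q^C\sqrt N\Lambda}+\frac{\widehat W}{2\Lambda}.$$
For large $C$, the first two hypotheses of Proposition 6 follow from the induction hypothesis, (2.11) and (2.16). By (2.9) and (2.16), the matrix elements of the commutators are $\lesssim(\theta\sqrt N)^{-1}$. Proposition 6 therefore applies with $\eta=\theta^3$ to any unit vector $\psi\in\mathcal B_{J_q+2}$.

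Fix an outcome $\tilde\psi$ and write $T_q=T_q(\tilde\psi)$. Splitting a general $W$ of degree $q-2$ into self-adjoint parts gives
$$\|\widehat W\tilde\psi\|^2\le|\langle T_{q-2},W\rangle|^2+C\theta^3\Lambda^2\|W\|^2.\tag{2.17}$$

*Step 2: The moments of an outcome.* Let $Z$ be a component of $T_q$ containing a creation operator. Then $\|Z\|^2=\langle\tilde\psi,\widehat Z\tilde\psi\rangle$. By (2.11), (2.16) and (2.17),
$$\|Z\|^4\lesssim N\sum_{|S|=2}|\langle T_{q-2},\partial_SZ\rangle|^2+N\theta^3\Lambda^2\|Z\|^2.$$
The sum equals $\sup_{\|B\|=1}|\langle Z,B\wedge T_{q-2}\rangle|^2$. Splitting $B$ into components, we can write this inner product as a sum of three terms $\langle T_q,B_i\wedge W_i\rangle$, with $\|B_i\|\le1$ and $\|W_i\|\le\|T_{q-2}\|\le\Lambda$. By Wick's theorem, (2.13) and the induction hypothesis, each term is bounded in modulus by
$$\|\widehat B_i^*\tilde\psi\|\|\widehat W_i\tilde\psi\|+Q^C\Lambda\|W_i\|\lesssim\varrho\Lambda^2.$$
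Thus $z=\|Z\|/(\sqrt N\Lambda)$ obeys $z^4\lesssim\kappa^{-1/2}+\theta^3z^2$, and so $z\lesssim\theta^{3/2}$. The remaining component obeys the same bound, since $T_q=T_q^*$. Averaging over the outcomes gives $\|T_q(\psi)\|\lesssim\theta^{1/2}\Lambda_q$. For large $\kappa$ we conclude that
$$\|T_q(\psi)\|\le\Lambda_q/4.\tag{2.18}$$

*Step 3: Closing the induction.* The bound (2.18) holds on all of $\mathcal B_{J_q+1}$. If $\|\psi\|\ge1/L$, we normalize $\psi$, and otherwise (2.12) suffices. By polarization, $|\langle\psi',\widehat Z\psi\rangle|\le\Lambda_q$ for unit $Z$ and $\psi,\psi'\in\mathcal B_{J_q+1}$.

For $\psi\in\mathcal B_{J_q}$, (2.14) allows the choice $\psi'=\widehat Z\psi/\max(\|\widehat Z\psi\|,\Lambda_q)$. This gives $\|\widehat Z\psi\|\le\Lambda_q$ and proves (2.15). $\square$

### 2.5 Fixed Orders

The next estimate rests on a Hilbert–Schmidt analogue of the de Finetti theorem of [11], which we derive from Proposition 6. Put
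$$\beta_k=\frac1{2\pi}\int_0^{2\pi}|\cos\omega|^k\,d\omega.$$
Then $\beta_k<1$ for $k\ge1$, and $\beta_k\to0$.

**Proposition 8.** *For fixed $k\ge1$ and $N\to\infty$, uniformly in $\mathfrak h$ and in normalized $\Psi$,*
$$r_k(\Psi)\le r_1(\Psi)+(1-r_1(\Psi))\beta_k+o(1).$$

**Proof:** Constants may now depend on $k$. Apply Proposition 6 with the zero seminorm, $Q=2$, $\eta=N^{-1/20}$ and
$$O(Z,B)=C^{-1}\big(N^{-k/2}\widehat Z+N^{-1/2}\widehat B\big),\qquad\mathcal X_0=\{Z=0\},$$
where $Z=Z^*$ and $B=B^*$ have degrees $2k$ and $2$. The hypotheses follow from (2.9) and (2.12).

We obtain a random unit vector $\tilde\psi$ with at most $N'=N+o(N)$ particles. Its mean moments of orders $2$ and $2k$ agree with those of $\Psi$ up to $o(N^{1/2})$ and $o(N^{k/2})$. In each outcome, $M=T_2(\tilde\psi)$ satisfies
$$\|(\widehat B-\langle M,B\rangle)\tilde\psi\|=o(\sqrt N)\|B\|.\tag{2.19}$$
The entries of $M$ are those of the one-body matrix $\gamma$ and the pairing matrix $\alpha$ of $\tilde\psi$. The generalized one-body density matrix lies between $0$ and $1$. Hence $M$, viewed as a matrix, has operator norm at most $C$, and $\|M\|^2=\operatorname{tr}(\gamma^2+\alpha\alpha^*)\le N'$.

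Put $M_j=M^{\wedge j}/j!$. Contracting $M_j$ with $B$ uses either one factor $M$ or two. The second possibility replaces two factors by a tensor of norm $O(\|B\|)$, by the operator norm bound. So for unit $B$ and $W$,
$$\langle M_j,B\wedge W\rangle=\langle M,B\rangle\langle M_{j-1},W\rangle+O(N^{j/2-1}).\tag{2.20}$$

We claim that $T_{2j}(\tilde\psi)=M_j+o(N^{j/2})$ for $j\le k$, and argue by induction. By Wick's theorem, (2.12) and (2.19), the tensors $T_{2j}$ obey the recursion (2.20) with error $o(N^{j/2})$. Hence each component $Z$ of $T_{2j}-M_j$ satisfies
$$\sigma:=\sup_{\|B\|=\|W\|=1}|\langle Z,B\wedge W\rangle|=o(N^{j/2}),\qquad\|Z\|=O(N^{j/2}).$$
By self-adjointness we may assume that $Z$ contains a creation operator. We have
$$\|Z\|^2=\langle\tilde\psi,\widehat Z\tilde\psi\rangle-\langle M_j,Z\rangle,$$
and the last term is $O(\sigma N^{j/2})$.

For the first term we use (2.11) and normal-order its right side. The part of degree $4j-4$ has coefficient tensor $\sum_{|S|=2}(\partial_SZ)^*\wedge\partial_SZ$. Its norm is at most $C\sigma\|Z\|$, because the matrix with columns $\partial_SZ$ has operator norm $\sigma$ and Hilbert–Schmidt norm at most $C\|Z\|$. The other parts have degree at most $4j-6$ and coefficient norm at most $C\|Z\|^2$. By (2.12),
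$$|\langle\tilde\psi,\widehat Z\tilde\psi\rangle|^2\le CN^j\sigma\|Z\|+CN^{j-1/2}\|Z\|^2=o(N^{2j}).$$
This proves the claim.

Let $M'$ be an independent copy of $M$, and let $M'(\omega)$ result from replacing $\alpha'$ by $e^{i\omega}\alpha'$. Averaging over $\omega$ selects the component with $k$ creation operators. Iterating (2.20), we find
$$r_k(\Psi)=\mathbb E\,\frac1{2\pi}\int_0^{2\pi}\Big(\frac{\langle M,M'(\omega)\rangle}{N'}\Big)^kd\omega+o(1).$$
The quotient has the form $a+b\cos(\omega+\omega_0)$, with $a=\operatorname{tr}(\gamma\gamma')/N'\ge0$ and $b\ge0$. It has modulus at most $1$, so $a+b\le1$. By convexity, its $k$-th power is at most $a+(1-a)|\cos(\omega+\omega_0)|^k$. Finally, $\mathbb Ea=r_1(\Psi)+o(1)$. $\square$

### 2.6 Proof of Theorem 2

The preceding results combine into the following Fourier estimate.

**Proposition 9.** *For $0<v\le\frac12$,*
$$\|G_{v,\phi}\|\le\frac C{1+Nv\sin^2\phi}.\tag{2.21}$$
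*Consequently $\|r_k\|\le C$ for all $k\le N/2$. Moreover, $\sup_{\cos\phi\le0}\|G_{v,\phi}\|\to0$ as $Nv\to\infty$.*

**Proof:** Let $\epsilon=\|G_{v,\phi}\|$ be attained at $\psi_1,\dots,\psi_4$. The vector $\xi$ of Proposition 5 is then $\epsilon\psi_1$, up to a phase. Hölder's inequality gives $\epsilon^4\le F_v(\psi_1)$. By Proposition 4, for each $0<\mu\le Nv$ there is $v'$ with $Nv'\in[\mu/8,\mu]$ and
$$\epsilon^{16}\le\sum_j\binom Nj(1-v')^{N-j}v'^j\,r_j(\psi_1).\tag{2.22}$$

Put $\kappa=Nv\sin^2\phi$, and suppose that $\kappa$ is large and $\epsilon\ge1/\kappa$. Proposition 5 gives $\|K^m\xi\|\le(CmN/\kappa)^{m/2}\le\varrho^m$ for $1\le m\le m_0$. Thus $|\psi_1|\le\kappa$, and Proposition 7 applies.

Take $\mu=Q/20$ in (2.22). For $j>Q/2$ we use $\binom Njr_j\le(eN/j)^j$, which follows from $F_{j/N}\le1$. The result is
$$\epsilon^{16}\le e^{-\mu/8}\sum_{j\le Q/2}(2\theta^2\mu)^j+\sum_{j>Q/2}\Big(\frac e{10}\Big)^j\le3e^{-Q/160}.$$
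Since $Q\ge2\log^2\kappa$, this contradicts $\epsilon\ge1/\kappa$. Together with $\epsilon\le1$, this proves (2.21).

Let $1\le k\le N/2$ and $\lambda=k/N$. Fourier inversion in (2.2) gives
$$r_k=\frac1{2\pi p_k}\int_{-\pi}^\pi e^{-ik\phi}G_{\lambda,\phi}\,d\phi,\qquad p_k=\binom Nk\lambda^k(1-\lambda)^{N-k}\ge\frac1{C\sqrt k}.\tag{2.23}$$
So (2.21) implies $\|r_k\|\le C$. By symmetry, $r_j(\Psi)\le C$ for every $j$.

For the last claim, suppose that $\epsilon$ stays bounded away from zero along a sequence with $\cos\phi\le0$ and $Nv\to\infty$. Proposition 5, with $m=1$ and $A$ proportional to $\gamma_1^{\psi_1}$, gives
$$r_1(\psi_1)\le\frac C{\epsilon^2Nv}\to0.$$
By Proposition 8, $r_j(\psi_1)\le\beta_j+o(1)$ for each fixed $j$. Fix $\mu$ and pass to a subsequence on which $Nv'$ converges. The right side of (2.22) is then asymptotically at most the average of $\beta_j$ over a Poisson distribution of mean at least $\mu/8$. This tends to zero as $\mu\to\infty$, a contradiction. $\square$

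We prove Theorem 2 in the following stronger form.

**Proposition 10.** *As $k\to\infty$, $\|r_k-F_{k/N}\|\to0$, uniformly in $N\ge2k$ and in $\mathfrak h$.*

**Proof:** Take any sequence of parameters and unit vectors with $k\to\infty$. Put $\lambda=k/N$, and let $f(v)$ be the value of $F_v$ on these vectors, a polynomial in $v$. For $\zeta\in\mathbb C$ define
$$z=\lambda e^{i\zeta/\sqrt k},\qquad v(\zeta)=\frac z{1-\lambda+z},\qquad g(\zeta)=f(v(\zeta))-f(\lambda).$$
By (2.2) and $\|G_{v,\phi}\|\le1$,
$$|f(v(\zeta))|\le\Big(\frac{1-\lambda+|z|}{|1-\lambda+z|}\Big)^N.$$
So on each compact set, the functions $g$ are eventually holomorphic and uniformly bounded.

For imaginary $\zeta$, the number $v(\zeta)$ is real and $v(\zeta)/\lambda\to1$. Write $1-2\lambda=\cos\omega$ and $1-2v(\zeta)=\cos\omega'$, so that $\omega\le\pi/2$ and $\omega'/\omega\to1$. Bernstein's inequality for trigonometric polynomials and (2.8) give
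$$\sup_n|P_n(\cos\omega)-P_n(\cos\omega')|\le\sup_n\min\big(n|\omega-\omega'|,\,C(n\omega)^{-1/2}\big)\to0.$$
By (2.7), $g\to0$ on the imaginary axis. Vitali's theorem now gives $g\to0$ everywhere.

From (2.23),
$$r_k-f(\lambda)=\frac1{2\pi p_k}\int_{-\pi/2}^{3\pi/2}e^{-ik\phi}\Big(G_{\lambda,\phi}-(1-\lambda+\lambda e^{i\phi})^Nf(\lambda)\Big)d\phi.$$
On $|\phi|\le\pi/2$, substitute $\phi=\zeta/\sqrt k$. The bracket becomes $(1-\lambda+z)^Ng(\zeta)$, which tends to zero. On the other half, substitute $\phi=\pi+\zeta/\sqrt k$. There the bracket tends to zero by the last claim of Proposition 9 and the bound
$$|1-\lambda+\lambda e^{i\phi}|^N\le e^{-k(1-\cos\phi)/2}.$$
By this bound and (2.21), the bracket is at most $C/(1+\zeta^2)$ on both halves. Since $p_k\sqrt k\ge C^{-1}$, dominated convergence completes the proof. $\square$

### 2.7 Proof of Theorem 1

It remains to turn the asymptotic estimates into an exact inequality. For this we show that their errors are small compared with the distance from a Slater state. We now allow $\dim\mathfrak h=\infty$.

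Let $\mathcal M=\sum_{p>N}n_p$. We write $\Psi_{>m}$, $\Psi_{\le m}$ and so on for the spectral parts of $\Psi$ with respect to $\mathcal M$. Let $\|E\|_m$ be the norm of a form restricted to $\{\mathcal M\le m\}$. Expand $F_v=\sum_jf_jv^j$ on $\bigwedge^N\mathfrak h$. Comparison with (2.2) gives
$$r_k=\sum_{j\le k}f_j\binom kj\Big/\binom Nj.\tag{2.24}$$

We will use two symmetries.

* The forms $r_j$ are invariant under applying $e^{it\mathcal M}$ to all entries. On eigenvectors of $\mathcal M$ with eigenvalues $m_i$, they therefore vanish unless $m_1+m_2=m_3+m_4$. We refer to this as *conservation*.
* The particle-hole transformation $\prod_{p\le N}(c_p+c_p^*)$ only changes signs of Majorana operators. By (2.6), it leaves $F_v$ invariant. It maps an $N$-particle vector with $\mathcal M=m$ to a vector with $2m$ particles.

**Proposition 11.** *Let $1\le k\le N/2$ and $\lambda=k/N$.*

*(a) For integers $m\ge0$ and $j\ge1$, we have $\|f_j\|_m\le(4em/j)^j$ and*
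$$\|r_k-f_0-\lambda f_1\|_m+\|F_\lambda-f_0-\lambda f_1\|_m\le C(\lambda m)^2.$$

*(b) Let $E$ be a linear combination of the $r_j$, and let $s\in\{1,2\}$. If $\|E\|_m\le Am^s$ for all $m\ge0$, then $|E(\Psi)|\le CA\langle\Psi,\mathcal M^s\Psi\rangle$ for every unit vector $\Psi$.*

**Proof:** (a) Apply the particle-hole transformation and use (2.1). The trace is a polynomial in $u$ and $v$, and complex values of $u,v$ only insert unitary factors into the trace for $|u|,|v|$. By (2.5),
$$\|F_v\|_m\le(|1-v|+|v|)^{2m}\le e^{4m|v|},\qquad v\in\mathbb C.$$
Cauchy's estimate gives the bound on $f_j$. For $\lambda m\le1$, the second claim follows by summing over $j\ge2$, using (2.24) and $\binom kj/\binom Nj\le\lambda^j$. For $\lambda m>1$, it follows from $\|r_k\|\le C$, $\|F_\lambda\|\le1$ and $\|f_1\|_m\le4em$.

(b) We have $E(\Psi_{<1})=0$. For $m=1,2,4,\dots$, the difference $E(\Psi_{<2m})-E(\Psi_{<m})$ is a sum of four terms, each with one entry supported on $m\le\mathcal M<2m$. By conservation, one of the two entries on the other side of the semicolon must have $\mathcal M\ge m/2$. The difference is therefore at most $8A(2m)^s\|\Psi_{\ge m/2}\|^2$ in modulus. Summing over $m$ gives the claim. $\square$

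Suppose now that Theorem 1 fails along a sequence $N\to\infty$. By symmetry we may take $k\le N/2$. We may also assume that $\Psi$ is a non-Slater *maximizer* of $r_k$, with $r_k(\Psi)\ge1$. Indeed, if some state has $r_k>1$, we pass to a finite-dimensional $\mathfrak h$ and maximize there. Otherwise the counterexample is itself a maximizer. In both cases,
$$r_k(\Psi,\Psi;\xi,\Psi)=r_k(\Psi)\langle\xi,\Psi\rangle\qquad\text{for all }\xi\in\textstyle\bigwedge^N\mathfrak h.\tag{2.25}$$

Choose $e_1,\dots,e_N$ to be eigenvectors for the $N$ largest eigenvalues of $\gamma=\gamma_1^\Psi$. Brackets $\langle\cdot\rangle$ now denote expectations in $\Psi$ or $\Psi\otimes\Psi$. Put $\bar m=\langle\mathcal M\rangle$, which is positive because $\Psi$ is not a Slater state.

If $\nu_p$ are the eigenvalues of $\gamma$, then $\bar m=\sum_{p>N}\nu_p=\sum_{p\le N}(1-\nu_p)$. Comparing each $\nu_p$ with $\nu_N$ gives
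$$\bar m\le\operatorname{tr}\gamma(1-\gamma)=N(1-r_1(\Psi))=-f_1(\Psi)\le2\bar m.\tag{2.26}$$
After passing to a subsequence, either $k\to\infty$ or $k$ is constant.

#### The Case $k\to\infty$

Put $E=r_k-F_\lambda$ and $\epsilon=\|E\|$, so that $\epsilon\to0$ by Proposition 10. Proposition 11(a) gives $\|E\|_m\le\min(\epsilon,C\lambda^2m^2)\le C\sqrt\epsilon\,\lambda m$. By part (b) and the bound $|E(\Psi)|\le\epsilon$,
$$|E(\Psi)|\le C\sqrt\epsilon\,\min(1,\lambda\bar m).\tag{2.27}$$

Next we bound the tail of $\mathcal M$. Let $L$ be a large absolute constant, and let $m\ge m_*:=2L\bar m+L/\lambda$. Put
$$\ell=\Psi_{\le L\bar m},\qquad h=\Psi_{>m},\qquad\xi=\Psi_{>2m}.$$
By (2.25) and conservation,
$$\|\xi\|^2\le|r_k(h,\Psi;\xi,\Psi)|+|r_k(\Psi_{\le m},h;\xi,\Psi)|.$$
Replace $r_k$ by $F_\lambda$, and replace $\Psi$ and $\Psi_{\le m}$ by $\ell$. Since $\|\Psi-\ell\|\le L^{-1/2}$, the error is at most $C(\epsilon+L^{-1/2})\|h\|\|\xi\|$.

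In the two remaining terms we apply the particle-hole transformation and redistribute the weights in (2.1). Put $u=1-\lambda$.

* In $F_\lambda(h,\ell;\xi,\ell)$, each row index joins $h$ or $\xi$ to a copy of $\ell$. The trace is unchanged if we use $X_{u,\lambda/2}$ for $h,\xi$ and $X_{u,2\lambda}$ for $\ell$.
* In $F_\lambda(\ell,h;\xi,\ell)$, the same holds for the column indices. We use $X_{u-\lambda/2,\lambda}$ for $h,\xi$ and $X_{u',\lambda}$ for $\ell$, where $u'=u^2/(u-\lambda/2)\le u+\lambda$.

By Hölder's inequality and (2.5), both terms are bounded by
$$(1-\lambda/2)^m(1+\lambda)^{L\bar m}\|h\|\|\xi\|\le e^{-L/2}\|h\|\|\xi\|.$$
For large $L$ and $k$, we conclude that $\|\Psi_{>2m}\|\le\frac14\|\Psi_{>m}\|$ for all $m\ge m_*$. Since $\|\Psi_{>m_*}\|^2\le\bar m/m_*$, a dyadic summation gives
$$\langle\mathcal M^2\rangle\le Cm_*\bar m\le C\bar m(\bar m+1/\lambda).\tag{2.28}$$

Let $D=\mathsf S(\mathsf S+1)$. Expanding (2.7) in $v$ gives $f_1(\Psi)=-\langle D\rangle$ and $f_2(\Psi)=\frac14\langle D(D-2)\rangle$. By (2.26) and Proposition 11, $\bar m\le\langle D\rangle\le2\bar m$ and $\langle D^2\rangle\le C\langle\mathcal M^2\rangle$. Now (2.8), Cauchy–Schwarz and (2.28) yield
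$$1-F_\lambda(\Psi)\ge\frac1C\Big\langle\frac{\lambda D}{1+\lambda D}\Big\rangle\ge\frac1C\,\frac{\langle\lambda D\rangle^2}{\langle\lambda D(1+\lambda D)\rangle}\ge\frac1C\min(1,\lambda\bar m).$$
Together with (2.27), this gives $r_k(\Psi)<1$ for large $k$, a contradiction.

#### The Case of Constant $k$

Proposition 8 and $r_k(\Psi)\ge1$ force $r_1(\Psi)\to1$ and $r_k(\Psi)\to1$. By (2.26), $\bar m=o(N)$.

Define the $k$-body operator $H$ by $\langle\psi',H\psi\rangle=r_k(\psi,\Psi;\psi',\Psi)$. Then (2.25) says that $H\Psi=r_k(\Psi)\Psi$. Define $H_0$ in the same way from $e_1\wedge\cdots\wedge e_N$. Explicitly,
$$H_0=\binom{N-\mathcal M}k\Big/\binom Nk,\qquad1-\frac{k\mathcal M}N\le H_0\le1-\frac{\mathcal M}N.$$
Cauchy–Schwarz for the Hilbert–Schmidt inner product and $\|r_k\|\le C$ give
$$\|H-H_0\|_{\rm op}^2\le C\big(r_k(\Psi)+1-2\langle H_0\rangle\big)\to0.$$

Fix $\delta>0$, and project the identity $(r_k(\Psi)-H_0)\Psi=(H-H_0)\Psi$ onto $\{\mathcal M>\delta N\}$. Since $H$ changes $\mathcal M$ by at most $k$,
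$$\delta\|\Psi_{>\delta N}\|\le o(1)\,\|\Psi_{>\delta N-k}\|.$$
Markov's inequality then gives $\|\Psi_{>\delta N}\|^2=o(\bar m/N)$, and hence $\langle\mathcal M^2\rangle\le(\delta+o(1))N\bar m$. By Proposition 11 and (2.26),
$$r_k(\Psi)\le1-\lambda\bar m+C\lambda^2\langle\mathcal M^2\rangle\le1-\lambda\bar m\big(1-Ck\delta-o(1)\big).$$
For small $\delta$ and large $N$ this is less than $1$, again a contradiction. This proves Theorem 1. $\square$
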